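\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\i}{\mathbf{i}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\BM}{\mathbf{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
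\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Strong approximation of Gaussian $\beta$ ensemble characteristic
polynomials: all mesoscopic scales and multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the characteristic polynomial $\varphi_N$ of the Gaussian
$\beta$-ensemble for every $\beta>0$. We couple it with the exponential of a
Gaussian analytic function on all scales above the microscopic one, in the bulk
and at the edges. At height $\eta$ above the bulk the relative error is of order
$1/(N\eta)$, with no logarithmic loss, and no coupling does better when
$\beta\ne2$. On the spectrum itself, we prove that
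$|\varphi_N(x)|^\gamma/\E|\varphi_N(x)|^\gamma\,\d x$ converges to Gaussian
multiplicative chaos throughout the subcritical phase $0<\gamma<\sqrt{2\beta}$,
and to zero for larger $\gamma$. The coupling rests on an explicit splitting of
the covariance of Dyson Brownian motion. The convergence to chaos rests on the
Brascamp--Lieb inequality and needs no two-point Fisher--Hartwig asymptotics.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $\beta>0$. The \emph{Gaussian $\beta$-ensemble} (G$\beta$E) is the law on
$\{\lambda_1<\dots<\lambda_N\}$ with density proportional to $e^{-H}$, where
\begin{equation}\label{eq:H}
H(\lambda)=\beta N\sum_i\lambda_i^2-\beta\sum_{i<j}\log(\lambda_j-\lambda_i).
\end{equation}
Its empirical measure converges to the semicircle law
$\varrho(\d x)=\frac2\pi\sqrt{1-x^2}\,\d x$ on $[-1,1]$, and its characteristic
polynomial is $\varphi_N(z)=\prod_i(z-\lambda_i)$. By Johansson's central limit
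theorem \cite{Joh98}, the fluctuations of $\log\varphi_N$ away from $[-1,1]$ are
asymptotically Gaussian. The boundary values of the limit form a
\emph{log-correlated field}. This raises two questions: how closely, and how
near to the spectrum, can $\log\varphi_N$ be coupled with its limit? Do powers
of $|\varphi_N|$ converge on the spectrum to \emph{Gaussian multiplicative
chaos} (GMC)?

Lambert and Paquette \cite{LP23} obtained a coupling with error $N^{-1/15}$ at
height $N^{-1/9}$ by analyzing the transfer matrices of the tridiagonal model,
and they posed the second question. They later described $\varphi_N$ in
microscopic windows at the edge \cite{LP20} and in the bulk \cite{LP25}. For
finitely many smooth linear statistics, Wasserstein rates of order $1/N$ are
known, see \cite{AHMP24} and the earlier work \cite{LLW19}.

Convergence to GMC on the spectrum was proved for $\beta=2$ in \cite{BWW18} (the
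$L^2$ phase) and \cite{CFLW21} (the subcritical phase), and for $\beta=1,4$ and
small exponents in \cite{Kiv20}. For general $\beta$ it was conjectured in
\cite[Section 1.3]{BMP22}. The closest result that we know is due to Bourgade,
Lopatto and Zeitouni \cite{BLZ23}, who prove it for the field regularized at
height $(\log N)^{1000}/N$. For the circular $\beta$-ensemble, both the
convergence \cite{CN26,LN24} and Fisher--Hartwig asymptotics \cite{CMNN26} are
known, by methods based on the Szeg\H{o} recursion.

\subsection{The Gaussian field}

Let $\sigma(z)=\sqrt{z^2-1}\sim z$ at infinity, and let $J(z)=z-\sigma(z)$, which
maps $\C\setminus[-1,1]$ conformally onto $\D\setminus\{0\}$. We always write
$\zeta=J(z)$ and $\omega=J(w)$. With $\xi_1,\xi_2,\dots$ i.i.d.\ real standard
Gaussians, set
\[
\W(z)=\sum_{k\ge1}\frac{\xi_k}{\sqrt k}\,\zeta^k,\qquad\text{so that}\qquad
\E[\W(z)\W(w)]=-\log(1-\zeta\omega).
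\]
Let $\pi_N=\E\varphi_N$ be the monic Hermite polynomial for the weight
$e^{-2Nx^2}$, and let $\lambda_*=\max(1,|\lambda_1|,|\lambda_N|)$. Given a
coupling of the G$\beta$E with $\W$, define the error $\cR_N$ by
\begin{equation}\label{eq:R}
\varphi_N(z)=\pi_N(z)\,
\frac{\exp\big(\sqrt{2/\beta}\,\W(z)\big)}{\E\exp\big(\sqrt{2/\beta}\,\W(z)\big)}
\;e^{\cR_N(z)},
\end{equation}
with $\cR_N$ holomorphic off $[-\lambda_*,\lambda_*]$ and vanishing at infinity.

\subsection{Strong approximation in the plane}

Let $d(z)=\dist(z,[-1,1])$, $\kappa(z)=\min|z\pm1|$, and
\[
\cN(z)=N(1-|\zeta|)\,|1-\zeta^2|^2,\qquad
\cG_z=\{\lambda_*\le1+\kappa(z)/2\}.
\]
For bounded $z$ we have $\cN\asymp Nd\sqrt\kappa$. This is the number of
eigenvalues on the scale of $z$: it is of order $N\Im z$ above the bulk and
$N(z-1)^{3/2}$ for real $z>1$. The event $\cG_z$ excludes an outlying eigenvalue
close to $z$.

\begin{theorem}\label{thm:planar}
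There are constants $C,c>0$, depending only on $\beta$, and for each $N$ a
coupling of the G$\beta$E with $\W$, such that for all $q\ge1$ and all $z$ with
$\cN(z)\ge C$,
\begin{equation}\label{eq:main}
\big\|\cR_N(z)\1_{\cG_z}\big\|_{L^q}\le\frac{Cq^9}{\cN(z)},\qquad
\P[\cG_z^c]\le Ce^{-c\sqrt{\cN(z)}}.
\end{equation}
Moreover, for all $t\ge C$,
\begin{equation}\label{eq:uniform}
\P\Big[\,|\cR_N(z)|\le\frac t{\cN(z)}\ \text{ for all $z$ with }\cN(z)\ge t\Big]
\ge1-CNe^{-ct^{1/9}}.
\end{equation}
\end{theorem}

Thus the error tends to zero whenever $\cN(z)\to\infty$. When $\cN(z)$ is of
order one, single eigenvalues are visible, and this is the regime of the
non-Gaussian limits of \cite{LP20,LP25}. By \eqref{eq:uniform}, the
approximation is uniform down to height $(\log N)^{10}/N$ in the bulk.

For comparison, \cite[Theorem 1.4]{LP23} gives the error $N^{-1/15}$, with
probability $1-e^{-cN^{1/45}}$, on compact parts of the region
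$\{|\Im z|\ge N^{-1/9}\}\cup\{|\Re z|\ge1+N^{-2/9}/2\}$. There
$\cN\gtrsim N^{2/3}$, so \eqref{eq:uniform} gives $N^{-7/15}$ with a probability
of the same form, and $N^{-2/3}(\log N)^{10}$ with overwhelming probability.

The rate in \eqref{eq:main} cannot be improved in general.

\begin{proposition}\label{prop:sharp}
Let $\beta\ne2$, $x\in(-1,1)$ and $z=x+\i\eta_N$ with $1/N\ll\eta_N\ll1$. There
is $c>0$ such that for large $N$ and every coupling,
$\sup_{|w-z|=\eta_N/2}\|\cR_N(w)\|_{L^2}\ge c/(N\eta_N)$.
\end{proposition}

\subsection{Multiplicative chaos on the spectrum}

Let $T_k,U_k$ be the Chebyshev polynomials and
$p_k=\sqrt{2/(\beta k)}\,T_k$. On $[-1,1]$, the field $\sqrt{2/\beta}\Re\W$ is the
series $\sum_k\xi_kp_k$, with covariance $-\beta^{-1}\log|2(x-y)|$. For
$\gamma>0$ define measures on $[-1,1]$ by
\[
\mu_N(\d x)=\frac{|\varphi_N(x)|^\gamma}{\E|\varphi_N(x)|^\gamma}\,\d x,\qquad
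\mu^{(n)}(\d x)=\exp\sum_{k\le n}\Big(\gamma\xi_kp_k(x)-\frac{\gamma^2}2p_k(x)^2\Big)\d x .
\]
The martingale $\mu^{(n)}$ converges almost surely to the GMC measure
$\mu_\gamma$. It is classical that $\mu_\gamma$ is non-zero if and only if
$\gamma<\sqrt{2\beta}$; see \cite{Kah85,Sha16,Ber17}.

\begin{theorem}\label{thm:gmc}
Let $\beta>0$. Suppose that the G$\beta$E for all $N$ and $\W$ are defined on one
probability space, with $\sup_{|z|=4}|\cR_N(z)|\to0$ in probability. Let
$f\in L^1([-1,1])$. If $0<\gamma<\sqrt{2\beta}$, then
\[
\E|\mu_N(f)-\mu_\gamma(f)|\to0\qquad\text{as }N\to\infty.
\]
If $\gamma\ge\sqrt{2\beta}$, then $\mu_N(f)\to0$ in probability.
\end{theorem}

The hypothesis holds for the couplings of Theorem~\ref{thm:planar}, taken
conditionally independent given $\W$. In particular $\mu_N\to\mu_\gamma$ in law
for all $\beta,\gamma>0$. This answers the question of \cite{LP23} and proves the
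conjecture of \cite{BMP22} on $|\varphi_N|$ for the Gaussian potential.

\begin{remark}
Our coupling is not built from the entries of the tridiagonal matrix, so it does
not replace the estimates of \cite{LP23} on partial products of transfer
matrices. We make no claim of optimality in the bulk for $\beta=2$, nor for the
power $q^9$. Negative exponents, the counting function and the renormalized
critical chaos are not treated.
\end{remark}

\subsection{Organization}

Section~\ref{sec:prel} fixes the notation and lists the results that we quote.
Section~\ref{sec:loop} proves a local law by the moment method of Bourgade, Mody
and Pain \cite{BMP22}. Theorem~\ref{thm:planar} and Proposition~\ref{prop:sharp}
are proved in Section~\ref{sec:coupling}. There we follow Dyson Brownian motion
along characteristics, as in \cite{HL19,Bou22,BF22}, and compare two martingales
through their brackets, in the spirit of \cite{EMZ20}. The new step is
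Lemma~\ref{lem:split}, which gives the right error on all scales at once.
Theorem~\ref{thm:gmc} is proved in Section~\ref{sec:gmc}, and the argument is
outlined in Section~\ref{sec:overview}. Appendix~\ref{app} concerns the map $J$
and the Hermite polynomials.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

The constants $C,c$ and those implied by $\lesssim,\asymp,O(\cdot)$ depend only on
$\beta$, unless we say otherwise, and $N$ is large. We write $\|\cdot\|_q$ for the
$L^q$ norm and $\eta=|\Im z|$. Let
\[
\fn=\sum_i\delta_{\lambda_i}-N\varrho,\qquad S(z)=\sum_i\frac1{z-\lambda_i},\qquad
m(z)=2J(z),\qquad\Delta=S-Nm .
\]
Here $m$ is the Stieltjes transform of $\varrho$. Let
$X(z)=\int\log(z-x)\,\fn(\d x)$ be the primitive of $\Delta$ that vanishes at
infinity. We will use the identities
\begin{equation}\label{eq:J1}
z-w=\frac{(\omega-\zeta)(1-\zeta\omega)}{2\zeta\omega},\quad
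\sigma=\frac{1-\zeta^2}{2\zeta},\quad J'=-\frac J\sigma,\quad
\int\frac{\varrho(\d x)}{(z-x)(w-x)}=\frac{4\zeta\omega}{1-\zeta\omega},
\end{equation}
and the following comparisons, which are checked in Appendix~\ref{app}:
\begin{equation}\label{eq:J2}
d\asymp\frac{(1-|\zeta|)|1-\zeta^2|}{|\zeta|},\qquad
\kappa\asymp\frac{|1-\zeta^2|^2}{|\zeta|},\qquad
|\Im\sigma|\asymp\frac{\eta|\sigma|}d .
\end{equation}
In particular $\cN\lesssim Nd\sqrt\kappa\le N\kappa^{3/2}$. Finally,
$\cB\subset(-1,1)$ denotes a compact interval.

\subsection{Concentration}

The Hessian of \eqref{eq:H} is
\begin{equation}\label{eq:hess}
\nabla^2H(v,v)=2\beta N|v|^2+\beta\,\cE(v),\qquad
\cE(v)=\sum_{i<j}\frac{(v_i-v_j)^2}{(\lambda_i-\lambda_j)^2}.
\end{equation}
Consequently an $L$-Lipschitz function of $\lambda$ is sub-Gaussian about its mean,
with variance proxy $O(L^2/N)$ \cite{BL00}. We also use the Brascamp--Lieb
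inequality \cite{BL76,BL00}. If a probability measure on an open convex set has
density $e^{-G}$, with $G\in C^2$ and $\nabla^2G>0$, then for smooth $F$,
\begin{equation}\label{eq:BL}
\Var F\le\E\sup_{v\ne0}\frac{(\partial_vF)^2}{\nabla^2G(v,v)}.
\end{equation}

We quote two estimates on the eigenvalues, both valid for all $\beta>0$. First,
\begin{equation}\label{eq:edge}
\P[\lambda_*>1+s]\le C\exp\big(-c\,(Ns^{3/2})^{1/2}\big),\qquad s>0.
\end{equation}
This is \cite[Corollary 1.6]{BMP22} for $s\le1$, and it extends to $s>1$ because
$\lambda_*$ is $1$-Lipschitz. It gives the second bound in \eqref{eq:main}.
Second, by the rigidity theorem \cite[Theorem 2.4]{BEY14}, for each $\alpha>0$
there is $c>0$ such that
\begin{equation}\label{eq:rigid}
\P[\cA_\alpha^c]\le e^{-N^c},\qquad
\cA_\alpha=\Big\{\lambda_*\le2,\ \sup_{u\in\R}|\fn((-\infty,u])|\le N^\alpha\Big\}.
\end{equation}

\section{Loop equations}\label{sec:loop}

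\subsection{The local law}

We need the local law both under $\P$ and under the tilted measures
\begin{equation}\label{eq:tilt}
\d\Q\propto\prod_{a=1}^3|\varphi_N(w_a)|^{t_a}\,\d\P,\qquad
\Re w_a\in\cB,\quad \frac1N\le\Im w_a\le4,\quad|t_a|\le T.
\end{equation}
Constants in statements about $\Q$ may depend on $\cB$ and $T$. Put
$Y=S^2-4NzS+4N^2=\Delta(\Delta-4N\sigma)$. For $\Im z>0$ and a smooth $F$ which is
bounded together with its gradient, integration by parts along the vector field
$(F/(z-\lambda_i))_i$ gives
\begin{equation}\label{eq:loop}
\E_\Q\Big[F\Big(\frac\beta2Y+\Big(\frac\beta2-1\Big)S'+K\Big)
+\sum_i\frac{\partial_iF}{z-\lambda_i}\Big]=0,
\end{equation}
where
\[
K=-\sum_a\frac{t_a}2\big(\Pi(z,w_a)+\Pi(z,\bar w_a)\big),\qquad
\Pi(z,w)=\sum_i\frac1{(z-\lambda_i)(w-\lambda_i)}=\frac{S(w)-S(z)}{z-w}.
\]
Under $\P$ we have $K=0$.

\begin{lemma}\label{lem:local}
Let $q\ge1$. For all $z\notin\R$,
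$\|\Delta(z)\|_q\lesssim\sqrt q\,d/\eta^2$. Under \eqref{eq:tilt},
$\|\Delta(z)\|_{L^q(\Q)}\lesssim_q1/\eta$ in the cone
$\mathscr C=\{z:\Im z>0,\ \dist(\Re z,\cB)\le\Im z\}$.
\end{lemma}

\begin{proof}
Let $\Im z>0$, $\Lambda=\min(|\Delta|,|\Delta-4N\sigma|)$ and $L=\Lambda+N|\sigma|$.
Since $\eta\le|\sigma|$,
\begin{equation}\label{eq:YL}
|Y|\asymp\Lambda L,\qquad|2\Delta-4N\sigma|\lesssim L,\qquad
\eta\sum_i|z-\lambda_i|^{-2}=|\Im S|\lesssim L.
\end{equation}
As $\Im S<0$, we have
$|\Delta-4N\sigma|=|S-2N(z+\sigma)|\ge2N\Im\sigma$. By \eqref{eq:J2},
\begin{equation}\label{eq:stab}
|\Delta|\le\Lambda\,(1+2|\sigma|/\Im\sigma)\lesssim\Lambda\,d/\eta.
\end{equation}
In the tilted case we take $z\in\mathscr C$, where $d\asymp\eta$,
$|\sigma|\asymp1+|z|$ and $|S|\lesssim L$. Let $\Sigma=\sum_a|S(w_a)|$ in that case,
and $\Sigma=0$ under $\P$. Treating $|z-w|\ge\eta/2$ and $|z-w|<\eta/2$ separately
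shows that $|\Pi(z,w)|\lesssim(|S(z)|+|S(w)|)/\eta$. Thus
$|K|\lesssim(L+\Sigma)/\eta$.

For an integer $q$, take $F=Y^{q-1}\bar Y^q$ in \eqref{eq:loop}. Since
$\partial_iY=(2\Delta-4N\sigma)(z-\lambda_i)^{-2}$, we obtain
\[
\E_\Q|Y|^{2q}\lesssim\eta^{-1}\E_\Q\big[|Y|^{2q-1}(L+\Sigma)\big]
+q\eta^{-2}\E_\Q\big[|Y|^{2q-2}L^2\big].
\]
H\"older's inequality gives
$\|Y\|_{2q}\lesssim(\sqrt q\|L\|_{2q}+\|\Sigma\|_{2q})/\eta$. As $L$ is an
increasing function of $\Lambda$, Chebyshev's association inequality gives
$\|\Lambda L\|_{2q}\ge\|\Lambda\|_{2q}\|L\|_{2q}$. Therefore
\begin{equation}\label{eq:Lambda}
\|\Lambda\|_{2q}\lesssim\frac1\eta\Big(\sqrt q+\frac{\|\Sigma\|_{2q}}{\|L\|_{2q}}\Big).
\end{equation}
With \eqref{eq:stab}, this proves the first claim. For the second, apply
\eqref{eq:Lambda} at the point $w_a$ that maximizes $\|S(w_a)\|_{2q}$. There
$\|\Sigma\|_{2q}\lesssim\|L\|_{2q}$, so $\|\Lambda(w_a)\|_{2q}\lesssim_qN$, and hence
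$\|\Sigma\|_{2q}\lesssim_qN$. Since $L\gtrsim N$ on $\mathscr C$, the claim follows
from \eqref{eq:Lambda} and \eqref{eq:stab}.
\end{proof}

\subsection{Eigenvalues beyond the edges}

Let $\hat\lambda_i$ be the point of $[-1,1]$ nearest to $\lambda_i$, and let
$\hat\Delta$ be defined as $\Delta$ with $\hat\lambda$ in place of $\lambda$.
Define vectors in $\C^N$ and a domain by
\[
u^0(z)=\Big(\frac{N^{-1/2}}{z-\lambda_i}\Big)_i,\qquad
u(z)=\Big(\frac{N^{-1/2}}{z-\hat\lambda_i}\Big)_i,\qquad
\mathscr D=\{z:N\sqrt\kappa\,\Im z\ge1\}.
\]

\begin{lemma}\label{lem:out}
For $q\ge1$ and $z\notin[-1,1]$:
\begin{itemize}
\item[(i)] $\|\hat\Delta(z)\|_q\lesssim q^{5/2}/d(z)$;
\item[(ii)] $\|\Delta(w)\1_{\cG_z}\|_q\lesssim\sqrt q/d(z)$ if $|w-z|\le d(z)/40$;
\item[(iii)] if $z\in\mathscr D$, then
$\|\Delta(z)^2\|_q+\|\Delta'(z)\|_q\lesssim q^9d^{-2}$ and
$\big\||u^0-u|\big\|_q\lesssim q^5N^{-7/6}\kappa^{-2}$.
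\end{itemize}
\end{lemma}

\begin{proof}
We use repeatedly that $M^ke^{-c\sqrt M/q}\lesssim_kq^{2k}$. Let
$n_*=\#\{i:|\lambda_i|>1\}$. The number of eigenvalues in $[1,1+s]$ is at most
$2s|\Im S(1+\i s)|$. By Lemma~\ref{lem:local}, its $L^q$ norm is
$\lesssim\sqrt q+Ns^{3/2}$. Split according to the dyadic value of
$N^{2/3}(\lambda_*-1)$ and use \eqref{eq:edge}, Cauchy--Schwarz and symmetry. This
gives
\[
\|n_*\|_q\lesssim q^{5/2},\qquad\|\lambda_*-1\|_q\lesssim q^{4/3}N^{-2/3}.
\]
Since $|\hat\Delta-\Delta|\le2n_*/\eta$, we get
$\|\hat\Delta\|_q\lesssim q^{5/2}d/\eta^2$. So (i) and (ii) hold if $\eta\ge d/20$.

If $\eta<d/20$, then $|\Re z|>1$ and $d=\kappa$. Let $x=\Re z$ and $r=d/4$. The
function $h=\hat\Delta$, or $h=\Delta\1_{\cG_z}$, is holomorphic near the closed
disc $|w-x|\le r$. On the boundary circle $|(w-x)^2-r^2|=2r|\Im w|$. Cauchy's
formula for $h(w)((w-x)^2-r^2)^2$ and Minkowski's inequality therefore turn the
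bound $d/|\Im w|^2$ on the circle into the bound $1/d$ on $\{|w-x|\le r/2\}$. This
proves (i) and (ii).

For (iii), put $M=N\kappa^{3/2}$, so that $d/\eta\le\kappa/\eta\le M$ and
$\P[\cG_z^c]\le Ce^{-c\sqrt M}$. On $\cG_z$ we use (ii) and Cauchy's formula. On
$\cG_z^c$ we use Cauchy--Schwarz with
$\|\Delta\|_{2q}\lesssim\sqrt qM^2/d$ and $\|\Delta'\|_{2q}\lesssim\sqrt qM^3/d^2$,
which follow from Lemma~\ref{lem:local}. This gives
$\|\Delta\|_q\lesssim q^{9/2}/d$ and $\|\Delta'\|_q\lesssim q^{13/2}/d^2$. Finally,
\[
|u^0-u|\le\sqrt{\frac{n_*}N}\;\frac{\lambda_*-1}{\kappa^2}\,\big(2+M\1_{\cG_z^c}\big),
\]
and the last claim follows from H\"older's inequality.
\end{proof}

\section{Coupling with a Gaussian log-correlated field}\label{sec:coupling}

\subsection{Splitting the covariance}

In this subsection we regard functions of $z$ as functions of $\zeta\in\D$. A dot
denotes the bilinear product. Let $e(\zeta)=(2\zeta^k)_{k\ge1}\in\ell^2$. By
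\eqref{eq:J1},
\begin{equation}\label{eq:cov}
u(\zeta)\cdot u(\omega)-e(\zeta)\cdot e(\omega)
=\frac{2\zeta\omega}{N(1-\zeta\omega)}\,
\frac{\hat\Delta(\omega)-\hat\Delta(\zeta)}{\omega-\zeta}.
\end{equation}
The right side is large if either point is close to the unit circle. We split it
into two terms, each of which is controlled by the scale of one point only.

\begin{lemma}\label{lem:split}
There is a holomorphic map $a:\D\to\ell^2$, real on $(-1,1)$ and depending
measurably on $\lambda$, such that
\begin{equation}\label{eq:gram}
u(\zeta)\cdot u(\omega)+a(\zeta)\cdot a(\omega)
=\big(e(\zeta)+a(\zeta)\big)\cdot\big(e(\omega)+a(\omega)\big)
\end{equation}
for all $\zeta,\omega\in\D$, and such that for $q\ge2$,
\begin{equation}\label{eq:abound}
\big\||a(\zeta)|\big\|_q\lesssim\frac{q^{5/2}|\zeta|}{N(1-|\zeta|)^{3/2}|1-\zeta^2|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D(\zeta)=(1-\zeta^2)\hat\Delta(\zeta)$. By Lemma~\ref{lem:out}(i) and
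\eqref{eq:J2}, $\|D(\zeta)\|_q\lesssim q^{5/2}/(1-|\zeta|)$ on $\D$. With principal
square roots, define
\[
\Theta(\zeta,\omega)=\frac{4D\big(\frac{\zeta+\omega}2\big)}
{\big(\sqrt{1-\zeta^2}+\sqrt{1-\omega^2}\big)^2},\qquad
A(\zeta,\omega)=\frac{2\zeta\omega}{N(1-\zeta\omega)}\,
\frac{\Theta(\zeta,\omega)-\hat\Delta(\zeta)}{\omega-\zeta}.
\]
The function $\Theta$ is symmetric and $\Theta(\zeta,\zeta)=\hat\Delta(\zeta)$.
Hence $A$ is holomorphic on $\D^2$, and $A(\zeta,\omega)+A(\omega,\zeta)$ equals
\eqref{eq:cov}. Moreover $A$ is continuous on $\D\times\overline\D$ and
$A(\zeta,0)=0$. So there is a holomorphic $a:\D\to\ell^2$ with
$A(\zeta,\omega)=a(\zeta)\cdot e(\omega)$, and \eqref{eq:gram} follows.

Both square roots have argument in $[-\pi/4,\pi/4]$, so the denominator of
$\Theta$ has modulus at least $|1-\zeta^2|$. Also
$1-|\zeta+\omega|/2\ge(1-|\zeta|)/2$. Therefore, uniformly in $|\omega|\le1$,
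\[
\|\Theta(\zeta,\omega)\|_q\lesssim\frac{q^{5/2}}{(1-|\zeta|)|1-\zeta^2|}.
\]
For $|\omega|=1$ we have $|1-\zeta\omega|=|\omega-\bar\zeta|$. The larger of
$|\omega-\zeta|$ and $|\omega-\bar\zeta|$ is at least
$\max(|\Im\zeta|,1-|\zeta|)\gtrsim|1-\zeta^2|$. Thus
\[
\int_{|\omega|=1}\frac{|\d\omega|}{|\omega-\zeta|^2|1-\zeta\omega|^2}
\lesssim\frac1{(1-|\zeta|)|1-\zeta^2|^2}.
\]
Parseval's identity and Minkowski's inequality now give \eqref{eq:abound}.
\end{proof}

\subsection{Construction of the coupling}

For every $\beta>0$, the equation
\[
\d\lambda_i=\frac{\d\BM_i}{\sqrt{\beta N}}
+\Big(\frac1{2N}\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-\lambda_i\Big)\d t
\]
has a unique strong solution in the closed Weyl chamber \cite{CL97}. It leaves the
G$\beta$E invariant. Indeed, its generator preserves the symmetric polynomials of
degree at most $k$, its values on them have mean zero under the G$\beta$E, and
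these moments determine the law. We take the stationary solution for
$t\in(-\infty,0]$. The G$\beta$E in Theorem~\ref{thm:planar} will be $\lambda(0)$.

Fix a configuration. By \eqref{eq:gram}, the families $e(\zeta)+a(\zeta)\in\ell^2$
and $u(\zeta)\oplus a(\zeta)\in\R^N\oplus\ell^2$, for $\zeta\in(-1,1)$, have the same
Gram matrix. So there is a real partial isometry $V$ that maps the first family to
the second and vanishes on the orthogonal complement of the first. The
Gram--Schmidt procedure along rational $\zeta$ shows that $V$ is a measurable
function of $\lambda$. By analytic continuation, $e+a$ lies in the complexified
initial space of $V$, and $V(e+a)=u\oplus a$, for all $\zeta\in\D$.

Let $\BM',\BM''$ be cylindrical Brownian motions on $\ell^2$, independent of each
other and of the dynamics. With $V_t=V(\lambda(t))$, set
\[
\d\tilde\BM=V_t^*(\d\BM\oplus\d\BM')+(I-V_t^*V_t)\,\d\BM''.
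\]
By L\'evy's theorem, $\tilde\BM$ is a cylindrical Brownian motion. By construction
$(e+a)\cdot\d\tilde\BM=u\cdot\d\BM+a\cdot\d\BM'$, that is,
\begin{equation}\label{eq:noise}
u\cdot\d\BM=e\cdot\d\tilde\BM+a\cdot(\d\tilde\BM-\d\BM').
\end{equation}
We define $\W$ through the i.i.d.\ standard Gaussians
$\xi_k=-\sqrt{2k}\int_{-\infty}^0e^{kt}\,\d\tilde\BM_k(t)$. Then
\begin{equation}\label{eq:Wint}
\sqrt{2/\beta}\,\W(z)=-\beta^{-1/2}\int_{-\infty}^0e(\zeta_t)\cdot\d\tilde\BM(t),
\qquad\zeta_t=e^t\zeta.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:planar}}

Let
$\cR^0=X-(\frac1\beta-\frac12)\log(1-\zeta^2)-\sqrt{2/\beta}\,\W$. Since
$\E\exp(\sqrt{2/\beta}\,\W)=(1-\zeta^2)^{-1/\beta}$, Lemma~\ref{lem:hermite} shows
that $\cR_N-\cR^0$ is deterministic and $O(1/\cN)$. It suffices to bound $\cR^0$.
By symmetry we assume $\Im z\ge0$, and we may take $q\ge2$.

\smallskip\noindent\underline{Step 1: the domain $\mathscr D$.}
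For $\Im z>0$, It\^o's formula gives
\[
\d X(z)=-\beta^{-1/2}u^0(z)\cdot\d\BM
+\Big(\sigma\Delta-\frac1{4N}\Big[\Delta^2+\Big(1-\frac2\beta\Big)(Nm'+\Delta')\Big]\Big)\d t.
\]
Let $z_t=J^{-1}(\zeta_t)$. Then $\dot z_t=-\sigma(z_t)$, so the term $\sigma\Delta$
cancels along $z_t$. As $m'=-4\zeta^2/(1-\zeta^2)$, the term with $m'$ integrates to
$(\frac1\beta-\frac12)\log(1-\zeta^2)$. By stationarity, $X(z_t)$ at time $t$ tends
to $0$ in probability as $t\to-\infty$. Using \eqref{eq:noise} and \eqref{eq:Wint},
we obtain
\begin{equation}\label{eq:Rformula}
\cR^0(z)=-\frac1{\sqrt\beta}\int_{-\infty}^0\big[(u^0-u)\cdot\d\BM+a\cdot(\d\tilde\BM-\d\BM')\big]
-\frac1{4N}\int_{-\infty}^0\Big[\Delta^2+\Big(1-\frac2\beta\Big)\Delta'\Big]\d t,
\end{equation}
where all integrands are evaluated at $z_t$ and $\lambda(t)$.

Let $z\in\mathscr D$ with $\cN(z)\ge1$. By Appendix~\ref{app}, $z_t\in\mathscr D$ and
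$|1-\zeta_t^2|\gtrsim|1-\zeta^2|+(1-e^t)$ for all $t\le0$. With \eqref{eq:J2} and
$1-|\zeta|\le|1-\zeta^2|$, this gives
\begin{gather}
\frac1N\int_{-\infty}^0\frac{\d t}{d(z_t)^2}\lesssim\frac1{\cN(z)},\label{eq:drift}\\
\int_{-\infty}^0\frac{|\zeta_t|^2\,\d t}{N^2(1-|\zeta_t|)^3|1-\zeta_t^2|^4}\lesssim\frac1{\cN(z)^2},
\qquad
\int_{-\infty}^0\frac{\d t}{N^{7/3}\kappa(z_t)^4}\lesssim\frac1{N^{7/3}|1-\zeta^2|^7}
\le\frac1{\cN(z)^2}.\notag
\end{gather}
A continuous martingale satisfies $\|M\|_q\lesssim\sqrt q\,\|[M]^{1/2}\|_q$. We apply
this, Minkowski's inequality, Lemma~\ref{lem:out}(iii) and \eqref{eq:abound} to
\eqref{eq:Rformula}. The result is
\begin{equation}\label{eq:onD}
\|\cR^0(z)\|_q\lesssim q^9/\cN(z).
\end{equation}

\smallskip\noindent\underline{Step 2: near the real axis.}
For any $z$ with $\cN(z)\ge C$, let $\eta_0=1/(N\sqrt\kappa)\lesssim d/\cN(z)$ and
$z'=z+\i\eta_0$. Then $z'\in\mathscr D$. If $C$ is large, $|z'-z|\le d/40$ and
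$\cN(z')\asymp\cN(z)$. On the segment $[z,z']$ we have
$\|(\cR^0)'\1_{\cG_z}\|_q\lesssim\sqrt q/d$. This follows from
Lemma~\ref{lem:out}(ii) and from
\[
\|\W'\|_2=\frac{|\zeta|}{|\sigma|(1-|\zeta|^2)}\lesssim\frac1d,\qquad
|\partial_z\log(1-\zeta^2)|\lesssim\frac1d.
\]
Integrating along the segment and using \eqref{eq:onD} at $z'$ proves
\eqref{eq:main}.

\smallskip\noindent\underline{Step 3: uniformity.}
The set $\{\zeta:\cN\ge t\}$ lies in $\{1-|\zeta|\ge1/(4N)\}$. It is therefore
covered by $O(N)$ discs with centres $\zeta_j$ in the set and radii
$(1-|\zeta_j|)/8$. On the doubled discs $\cN\asymp\cN(\zeta_j)$, and so
$\kappa\gtrsim(t/N)^{2/3}$. For small $c$, the event
$\cG=\{\lambda_*\le1+c(t/N)^{2/3}\}$ is thus contained in $\cG_z$ for all points of
the doubled discs, and on $\cG$ the function $\cR_N$ is holomorphic there. By
Cauchy's formula and \eqref{eq:main}, the supremum of $|\cR_N|\1_\cG$ over the
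$j$th disc has $L^q$ norm $\lesssim q^9/\cN(\zeta_j)$. Markov's inequality with
$q=ct^{1/9}$, a union bound and $\P[\cG^c]\le Ce^{-c\sqrt t}$ give
\eqref{eq:uniform}.\qed

\subsection{Proof of Proposition~\ref{prop:sharp}}

Write $\eta=\eta_N$, $G=\sqrt{2/\beta}\,\W'$ and $\Delta^\circ=\Delta-\E\Delta$. Let
$h(y)=(\bar z-y)^{-2}(z-y)^{-1}$. Equation \eqref{eq:loop} under $\P$, with
$F=\overline{\Delta^\circ(z)}$, reads
\[
2\beta N\sigma\,\E|\Delta^\circ|^2=N\!\int h\,\d\varrho
+\frac\beta2\E\big[\overline{\Delta^\circ}\Delta^2\big]
+\Big(\frac\beta2-1\Big)\E\big[\overline{\Delta^\circ}\Delta'\big]+\E\!\int h\,\d\fn .
\]
Dividing by $N$ and letting $N\to\infty$ at fixed $z$ shows that
$\int h\,\d\varrho=2\beta\sigma\E|G|^2$. In our coupling, \eqref{eq:onD} and
Cauchy's formula give $\eta(\Delta-G)\to0$ and $\eta^2(\Delta'-G')\to0$ in every
$L^q$. Odd moments of a centred Gaussian vector vanish, so the second term on the
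right is $o(\eta^{-3})$. The last term is $o(\eta^{-3})$ too: by partial
fractions it is $O(\eta^{-2}|\E\Delta|+\eta^{-1}|\E\Delta'|)$. The covariance of
$\W$ gives $\E|G|^2\asymp\eta^{-2}$ and $|\E[\bar GG']|\asymp\eta^{-3}$. For
$\beta\ne2$ we conclude that
\[
\big|\E|\Delta^\circ|^2-\E|G|^2\big|\asymp\frac1{N\eta^3},\qquad\text{hence}\qquad
\big|\|\Delta^\circ\|_2-\|G\|_2\big|\asymp\frac1{N\eta^2}.
\]
This last quantity does not depend on the coupling. In any coupling
$\cR_N'-\E\cR_N'=\Delta^\circ-G$, so $\|\cR_N'(z)\|_2\gtrsim1/(N\eta^2)$. Cauchy's
formula completes the proof.\qed

\section{Proof of Theorem~\ref{thm:gmc}}\label{sec:gmc}

\subsection{Overview of the proof}\label{sec:overview}

We have $\E\mu_N(\d x)=\d x$ and $\E\mu_\gamma(\d x)\le\d x$. So we may assume that
$f\ge0$ is continuous and supported in some $\cB$. From now on constants may
depend on $\gamma,\cB,f$, and estimates are used on a slightly larger interval
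when needed.

Let $(\xi,M)$ be a subsequential limit in law of $(\xi,\mu_N(f))$. In the
subcritical phase we prove two facts.
\begin{itemize}
\item $\E[M|\xi]=\mu_\gamma(f)$. This needs uniform integrability
(Sections~\ref{sec:exp} and~\ref{sec:mass}) and a one-point computation
(Section~\ref{sec:onepoint}).
\item $M$ is a function of $\xi$. The gradient of $\mu_N(f)$ is essentially the
Hilbert transform of $f\mu_N$, and $\cE$ is a discrete $H^{1/2}$ norm. So
\eqref{eq:BL} bounds the influence of the small scales by the logarithmic energy
of $\mu_N$ on these scales, which is small (Section~\ref{sec:conc}).
\end{itemize}
Identifying a chaos through its behaviour under shifts of the field is the point
of view of Shamov \cite{Sha16}. The form $\cE$ is a familiar tool in the
universality theory of log-gases, see e.g.\ \cite{BEY14}.

We write $\tau=\gamma^2/\beta$, so that the subcritical phase is $\tau<2$, and
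\[
\X(z)=\log|\varphi_N(z)|-N\mathcal U(z),\qquad
\mathcal U(z)=\int\log|z-y|\,\varrho(\d y).
\]
Thus $\X=\Re X$ off the real axis. The function $\mathcal U$ is $2$-Lipschitz, and
$\mathcal U(x)=x^2+\mathrm{const}$ on $[-1,1]$.

\subsection{Exponential moments}\label{sec:exp}

\begin{proposition}\label{prop:exp}
Uniformly for $w_a,t_a$ as in \eqref{eq:tilt},
\[
\log\E\exp\sum_at_a\X(w_a)=\frac1{2\beta}\sum_{a,b}t_at_b\log\frac1{|w_a-\bar w_b|}+O(1).
\]
\end{proposition}

\begin{proof}
Let $\Re z\in\cB$ and $\Im z=\eta>0$. In this proof, errors are measured in
$L^1(\Q)$. By Lemma~\ref{lem:local} and Cauchy's formula, $\Delta(z)^2$ and
$\Delta'(z)$ are $O(\eta^{-2})$. We claim that for $w=w_a$,
\begin{equation}\label{eq:force}
\frac{\Delta(w)-\Delta(z)}{z-w}+\frac{\Delta(\bar w)-\Delta(z)}{z-\bar w}
=\frac{2\Re\Delta(w)}{z-\bar w}+O(\eta^{-2}).
\end{equation}
If $|z-w|<\eta/4$, every term is $O(\eta^{-2})$, the first being an average of
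$-\Delta'$. Otherwise the terms with $\Delta(z)$ are $O(\eta^{-2})$, and we use
$\Delta(w)=O(1/\Im w)$ together with
$(z-w)^{-1}-(z-\bar w)^{-1}=O(\eta^{-2}\Im w)$.

Now take $F=1$ in \eqref{eq:loop} and divide by $2\beta N\sigma$. By \eqref{eq:J1}
and \eqref{eq:force},
\begin{align*}
\E_\Q\Delta(z)={}&\partial_z\Big[\Big(\frac1\beta-\frac12\Big)\log(1-\zeta^2)
-\sum_a\frac{t_a}\beta\big(\log(1-\zeta\omega_a)+\log(1-\zeta\bar\omega_a)\big)\Big]\\
&-\sum_a\frac{t_ac_a}{\sigma(z)(z-\bar w_a)}+O\Big(\frac1{N\eta^2}\Big),
\end{align*}
where $c_a=\Re\E_\Q\Delta(w_a)/(2\beta N)$ is \emph{real} and bounded. We integrate
along the vertical ray from $w_b$ to infinity and take real parts.

The error term contributes $O(1)$, because $\Im w_b\ge1/N$. So do the terms with
$c_a$. Indeed they are $O(\eta^{-2})$ for $\eta\ge1$, while for $\eta\le1$ the factor
$1/\sigma(z)$ is a purely imaginary constant plus $O(\eta)$, and
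$\Im\int\d z/(z-\bar w_a)$ is an angle. Finally
$|1-\omega_b\omega_a|\asymp1$ and $|1-\omega_b\bar\omega_a|\asymp|w_b-\bar w_a|$, by
\eqref{eq:J1}. Therefore
\[
\E_\Q\X(w_b)=\frac1\beta\sum_at_a\log\frac1{|w_b-\bar w_a|}+O(1).
\]
Replace $t$ by $st$, multiply by $t_b$, sum over $b$ and integrate over
$s\in[0,1]$.
\end{proof}

Let $\Q_x^+$ be the measure tilted by $|\varphi_N(x+\i/N)|^\gamma$, and put
\[
\rho(x)=N^{-\tau/2}e^{\gamma\X(x+\i/N)},\qquad Z(x)=N^{-\tau/2}\,\E e^{\gamma\X(x)}.
\]
By Proposition~\ref{prop:exp}, $\E\rho(x)\asymp1$ on $\cB$.

\begin{lemma}\label{lem:Z}
For every $\gamma>0$, $Z(x)\asymp1$ uniformly on $\cB$.
\end{lemma}

\begin{proof}
The upper bound follows from $|\varphi_N(x)|\le|\varphi_N(x+\i/N)|$. For the lower
bound, note that
$\frac12\int_{-1}^1\log|y+s|\,\d s-\log|y+\i|=O((1+y^2)^{-1})$. Summing over the
eigenvalues,
\[
\frac12\int_{-1}^1\X(x+s/N)\,\d s\ge\X(x+\i/N)-C-C|\Im S(x+\i/N)|/N.
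\]
The last term has bounded mean under $\Q_x^+$ by Lemma~\ref{lem:local}. Jensen's
inequality, first in $s$ and then under $\Q_x^+$, gives
$\int_{-1}^1Z(x+s/N)\,\d s\gtrsim1$. So $Z(x+s/N)\gtrsim1$ for some $|s|\le1$.
Translating all eigenvalues by $s/N$ gives
\[
\E|\varphi_N(x+s/N)|^\gamma=e^{-\beta s^2}\,
\E\big[|\varphi_N(x)|^\gamma e^{-2\beta s\sum_i\lambda_i}\big].
\]
By Cauchy--Schwarz, $Z(x+s/N)^2\lesssim Z(x)Z(x+2s/N)\lesssim Z(x)$.
\end{proof}

\subsection{Moments of the mass}\label{sec:mass}

Let $\bar\nu(\d x)=\1_\cB(x)\rho(x)\,\d x$. By Lemma~\ref{lem:Z},
$f\mu_N\le C\bar\nu$.

\begin{proposition}\label{prop:mass}
If $\tau<2$, there are $s\in(0,1)$ and $\theta>0$ such that for $1/N\le r\le2$,
\[
\E\sup_{y\in\R}\bar\nu([y-r,y+r])^{1+s}\lesssim r^\theta .
\]
In particular $\mu_N(f)$ is bounded in $L^{1+s}$.
\end{proposition}

\begin{proof}
Take $0<s<1-\tau/2$, $b=s/(1-s)$ and $\theta=s(1-\frac\tau{2(1-s)})>0$. For
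$x\in\cB$ and dyadic $r\in[1/N,4]$, let $A_r=\{y:r\le|x-y|+1/N<2r\}$ and
$R=e^{\gamma\X(x+\i r)}$. Proposition~\ref{prop:exp} gives, for $y\in A_r\cap\cB$,
\[
\E[\rho(x)\rho(y)R^{-1}]\lesssim r^{\tau/2},\qquad
\E[\rho(x)R^b]\lesssim r^{-\tau(b+b^2/2)}.
\]
By H\"older's inequality,
\[
\E[\rho(x)\bar\nu(A_r)^s]\le\E[\rho(x)R^{-1}\bar\nu(A_r)]^s\,
\E[\rho(x)R^b]^{1-s}\lesssim r^\theta.
\]
Hence, for an interval $I\subset\cB$ with $|I|\ge1/N$,
\[
\E\bar\nu(I)^{1+s}\le\int_I\sum_{r\le2|I|}\E[\rho(x)\bar\nu(A_r)^s]\,\d x
\lesssim|I|^{1+\theta}.
\]
Summing over a partition of $\cB$ into intervals of length $\asymp r$ proves the
claim.
\end{proof}

\subsection{The field seen from a point of the spectrum}\label{sec:onepoint}

Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-2,2]$. For small $\zeta$ we have
$X=-2\sum_kk^{-1}\zeta^k\int T_k\,\d\fn$. By the hypothesis of
Theorem~\ref{thm:gmc} and Lemma~\ref{lem:hermite}, there are constants $y_k$ such
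that
\[
\xi_k^N:=y_k-\sqrt{2\beta/k}\int\chi T_k\,\d\fn\quad\text{satisfies}\quad
\xi_k^N-\xi_k\to0\text{ in probability}.
\]
Each $\xi_k^N$ is $O(\sqrt N)$-Lipschitz in $\lambda$, so all its exponential
moments are bounded in $N$. We write $\xi^N=(\xi_k^N)_{k\le n}$ and
$p=(p_k)_{k\le n}$. Let $\Q_x$ be the measure tilted by $|\varphi_N(x)|^\gamma$.

\begin{proposition}\label{prop:onepoint}
For $\gamma>0$, $x\in(-1,1)$ and $n\ge1$, the law of $\xi^N$ under $\Q_x$ converges
to the Gaussian law with mean $\gamma p(x)$ and identity covariance.
\end{proposition}

\begin{proof}
\underline{Step 1: a change of variables.} This step follows the method of
\cite{Joh98}. For $t\in\R^n$, let
\[
\psi=\psi_t=\chi\sum_{k\le n}\frac{t_kU_{k-1}}{\sqrt{2\beta k}},\qquad
\Phi(y)=y+\frac{\psi(y)}N,\qquad\psi[y,y']=\frac{\psi(y)-\psi(y')}{y-y'}.
\]
Since $\mathrm{p.v.}\int U_{k-1}(y')\varrho(\d y')/(y-y')=2T_k(y)$ on $(-1,1)$, we
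have the polynomial identity
\[
\mathcal K\psi(y):=\int\psi[y,y']\varrho(\d y')-2y\psi(y)=-t\cdot p(y),\qquad|y|\le2.
\]
Apply $\Phi$ to each eigenvalue. Then
$\E\Psi(\lambda)=\E[\Psi(\Phi\lambda)\mathcal J]$, where
\[
\log\mathcal J=\beta\sum_{i<j}\log\Big(1+\frac{\psi[\lambda_i,\lambda_j]}N\Big)
+\sum_i\Big(\log\Phi'(\lambda_i)-2\beta\lambda_i\psi(\lambda_i)
-\frac{\beta\psi(\lambda_i)^2}N\Big).
\]
We expand in $1/N$ and write $\sum_i\delta_{\lambda_i}=N\varrho+\fn$. The terms of
order $N$ cancel, because
$\frac12\iint\psi[\cdot,\cdot]\,\d\varrho\,\d\varrho=2\int y\psi\,\d\varrho$. On the
event $\cA=\cA_{1/4}$, two integrations by parts give
$\frac1N\iint\psi[\cdot,\cdot]\,\d\fn\,\d\fn=O(N^{-1/2})$. So, uniformly on $\cA$,
\[
\log\mathcal J=\beta\int\mathcal K\psi\,\d\fn+\mathrm{const}+o(1)
=t\cdot\xi^N+c_t+o(1)
\]
for a constant $c_t$. In the same way, uniformly on $\cA$,
\[
\X(\Phi x)\big|_{\Phi\lambda}=\X(x)\big|_\lambda+\mathcal K\psi(x)+o(1).
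\]

The contribution of $\cA^c$ is
$\E[\Psi(\Phi\lambda)\mathcal J\1_{\cA^c}]=\E[\Psi\1_{\Phi(\cA^c)}]$. Since $\Phi$
moves points by $O(1/N)$, both $\cA^c$ and $\Phi(\cA^c)$ have probability at most
$e^{-N^c}$, by \eqref{eq:rigid} and \eqref{eq:edge}. These events are negligible by
H\"older's inequality, because the moments of $e^{\X(x)}$, $e^{\X(\Phi x)}$ and
$e^{t\cdot\xi^N}$ grow at most polynomially in $N$. The choice $\Psi=1$ now shows
that $c_t=-|t|^2/2$. The choice $\Psi=e^{\gamma\X(\Phi x)}$ and Lemma~\ref{lem:Z}
give
\begin{equation}\label{eq:laplace}
\log\E_{\Q_x}e^{t\cdot\xi^N}=\frac{|t|^2}2+\gamma\,t\cdot p(x)+h_N(\psi_t(x))+o(1),
\qquad h_N(s)=\log\frac{Z(x+s/N)}{Z(x)}.
\end{equation}

\smallskip\noindent\underline{Step 2: $Z$ does not oscillate.}
It remains to show that $h_N(s)\to0$ for each $s$. By Lemma~\ref{lem:Z},
$\limsup_N|h_N(s)|\le C$ with $C$ independent of $s$. Since
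$\sum_kU_{k-1}(x)^2/k=\infty$, for any $\epsilon>0$ we can find $n'$ and
$t\in\R^{n'}$ with $\psi_t(x)=1$ and $|t|^2\le\epsilon$. Apply \eqref{eq:laplace} to
the multiples $st$. Its left side is convex in $s$ and vanishes at $0$. Therefore,
for $|s|<s_0$,
\[
h_N(s)\le\frac{|s|}{s_0}\Big(C+\frac{\epsilon s_0^2}2\Big)+o(1),\qquad
h_N(s)+h_N(-s)\ge-\epsilon s^2-o(1).
\]
Take $s_0=\epsilon^{-1/2}$ and let $\epsilon\to0$. The first inequality gives
$\limsup h_N(\pm s)\le0$, and then the second gives $h_N(s)\to0$. So the Laplace
transforms \eqref{eq:laplace} converge to the Gaussian one.
\end{proof}

\subsection{Concentration given the large scales}\label{sec:conc}

Let $\vartheta_1,\vartheta_2,\dots$ be i.i.d., independent of everything else, with
density proportional to $e^{-V}$, where $V(y)=\sqrt{1+y^2}$. We condition on the
noisy observation
\[
\tilde\xi^N=(\xi_k^N+\epsilon\vartheta_k)_{k\le n}.
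\]
As in stochastic localization \cite{Eld13}, such a conditioning adds convexity in
the observed directions.

\begin{proposition}\label{prop:conc}
Let $\tau<2$ and $F_N=\log(1+\mu_N(f))$. For every $\epsilon_0>0$ there are $n$ and
$\epsilon>0$ such that $\limsup_N\E\Var(F_N\,|\,\tilde\xi^N)\le\epsilon_0$.
\end{proposition}

\begin{proof}
\underline{Step 1: regularization.} For $\delta\in(0,1)$, put $w=x+\i\delta/N$ and
\[
\nu(\d x)=f(x)\frac{|\varphi_N(w)|^\gamma}{\E|\varphi_N(x)|^\gamma}\,\d x,\qquad
F=\log(1+\nu(\R)).
\]
Then $f\mu_N\le\nu\le C\bar\nu$. Let $s_i=N(x-\lambda_i)$. If $|s_i|\le\sqrt\delta$
for some $i$, then $|\varphi_N(w)|^2\le2\delta|\varphi_N(x+\i/N)|^2$. Otherwise
\[
1-\Big|\frac{\varphi_N(x)}{\varphi_N(w)}\Big|^\gamma
\le\frac\gamma2\sum_i\frac{\delta^2}{s_i^2}
\le\gamma\delta\sum_i\frac1{1+s_i^2}=\frac{\gamma\delta}N|\Im S(x+\i/N)|.
\]
By Lemma~\ref{lem:local} under $\Q_x^+$, and since $\log^2(1+y)\le y$,
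\[
\|F-F_N\|_2^2\le\E[\nu(\R)-\mu_N(f)]\lesssim\delta^{\gamma/2}+\delta.
\]
It is thus enough to prove the proposition for $F$, with $\delta$ fixed. Constants
now also depend on $\delta$.

\smallskip\noindent\underline{Step 2: the conditional law.}
Given $\tilde\xi^N=y$, the law of $\lambda$ has potential
$H+\sum_kV((y_k-\xi_k^N)/\epsilon)$. The function $V'$ is bounded, and
$\nabla^2\xi_k^N$ is diagonal with bounded entries. So for large $N$, by
\eqref{eq:hess}, the Hessian of this potential is everywhere at least
\[
\cQ(v)=\beta\,\cE(v)+\beta N|v|^2
+\epsilon^{-2}\sum_{k\le n}V''(\vartheta_k)\,(\partial_v\xi_k^N)^2 .
\]
By \eqref{eq:BL},
\begin{equation}\label{eq:condvar}
\E\Var(F\,|\,\tilde\xi^N)\le\E\,\Gamma^2,\qquad
\Gamma=\sup_{v\ne0}\frac{|\partial_vF|}{\sqrt{\cQ(v)}}.
\end{equation}
With $\hat\nu=\nu/(1+\nu(\R))$, which has mass at most one,
\begin{equation}\label{eq:grad}
\partial_vF=\gamma\int\sum_ig_i(x)v_i\,\hat\nu(\d x),\qquad
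g_i(x)=\Re\frac1{\lambda_i-w}.
\end{equation}
Choose $\alpha>0$ with $2\alpha<(1-2\alpha)\theta/4$, where $\theta$ comes from
Proposition~\ref{prop:mass}. Since $\Gamma\lesssim N$ always, \eqref{eq:rigid}
allows us to work on $\cA_\alpha$.

\smallskip\noindent\underline{Step 3: a deterministic bound.}
Fix a small $\ell>0$. Let $r_j=2^{-j}\ell$ for $0\le j\le j_*$, where
$r_{j_*}\asymp N^{2\alpha-1}$. For $x\in\cB$, let
$I_j=\{i:|\lambda_i-x|\le r_j\}$ and $\Xi(x)=1+|S(w)|/N$. On $\cA_\alpha$,
\begin{equation}\label{eq:counts}
|I_j|\asymp Nr_j,\qquad\sum_{i\notin I_j}|g_i|\lesssim N\log(1/r_j),\qquad
\Big|\sum_{i\in I_j}g_i\Big|\lesssim N\,\Xi\log(1/r_j).
\end{equation}
Let $\bar v_j$ be the average of $v$ over $I_j$. Let $\cE_j(x)$ be the part of the
sum $\cE(v)$ with both indices in $I_j$. By Cauchy--Schwarz,
\begin{equation}\label{eq:poincare}
\sum_{i\in I_j}|v_i-\bar v_j|\le\Big(\sum_{i<i'\in I_j}(v_i-v_{i'})^2\Big)^{1/2}
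\le2r_j\sqrt{\cE_j},\qquad N|\bar v_{j+1}-\bar v_j|\lesssim\sqrt{\cE_j}.
\end{equation}

Let $\chi_0$ be smooth with $\1_{[-1/2,1/2]}\le\chi_0\le\1_{[-1,1]}$, and let
$c_i=\chi_0((\lambda_i-x)/\ell)$. For $i\in I_0$, let $j(i)$ be the largest
$j\le j_*$ with $i\in I_j$. Since $c_i=1$ on $I_1$, telescoping gives
\[
\sum_ig_iv_i=\sum_i(1-c_i)g_iv_i+\bar v_0\sum_ic_ig_i
+\sum_{j<j_*}(\bar v_{j+1}-\bar v_j)\sum_{i\in I_{j+1}}g_i
+\sum_{i\in I_0}c_ig_i\,(v_i-\bar v_{j(i)}).
\]
Define
\[
\mathsf L(v)=\sup_{x\in\cB}\Big(\Big|\sum_ic_iv_i\Big|+\Big|\sum_i(1-c_i)g_iv_i\Big|\Big).
\]
By \eqref{eq:counts} and \eqref{eq:poincare}, we have
$N|\bar v_0|\lesssim\ell^{-1}\mathsf L(v)+\sqrt{\cE_0}$ and
$|\sum_ic_ig_i|\lesssim N\Xi\log(1/\ell)$. In the last sum, $|g_i|\le2/r_j$ if
$j(i)=j<j_*$, and $|g_i|\le N/\delta$ always. Altogether,
\begin{equation}\label{eq:pointwise}
\Big|\sum_ig_iv_i\Big|\lesssim\Xi(x)\Big(\ell^{-2}\mathsf L(v)
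+\sum_{j\le j_*}\log(1/r_j)\sqrt{\cE_j(x)}+N^{2\alpha}\sqrt{\cE_{j_*}(x)}\Big),
\end{equation}
with a constant independent of $\ell$.

The coefficients of $v_i$ in $\mathsf L$ are the values at $\lambda_i$ of functions
on $[-2,2]$. For fixed $\ell$, these functions are bounded and Lipschitz, uniformly
in $x$ and $N$. Given $\epsilon'>0$, there are therefore $n$ and $C_{n,\ell}$ such
that each of them is within $\epsilon'$ of a combination of $T_1',\dots,T_n'$ with
coefficients at most $C_{n,\ell}$. Hence, adjusting $C_{n,\ell}$,
\begin{equation}\label{eq:low}
\mathsf L(v)\le2\epsilon'\sqrt N|v|+C_{n,\ell}\sum_{k\le n}|\partial_v\xi_k^N|
\lesssim\Big(\epsilon'+\epsilon\,C_{n,\ell}\sum_{k\le n}V''(\vartheta_k)^{-1/2}\Big)\sqrt{\cQ(v)}.
\end{equation}

\smallskip\noindent\underline{Step 4: conclusion.}
Let $\fm(r)=\sup_y\hat\nu([y-r,y+r])\le1$ and $\Upsilon=\int\Xi^2\,\d\hat\nu$. A pair
of indices contributes to $\cE_j(x)$ only for $x$ in an interval of length at most
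$2r_j$. Thus
\[
\int\Xi\sqrt{\cE_j}\,\d\hat\nu\le\sqrt{\Upsilon\,\fm(r_j)\,\cE(v)},\qquad
\int\Xi\,\d\hat\nu\le\sqrt\Upsilon.
\]
Lemma~\ref{lem:local} under $\Q_x^+$ gives
$\E\Upsilon^2\lesssim\E\int\Xi^4\,\d\bar\nu\lesssim1$. Proposition~\ref{prop:mass}
gives $\E\fm(r)^2\le\E\fm(r)^{1+s}\lesssim r^\theta$. So
$\|\sqrt{\Upsilon\fm(r)}\|_2\lesssim r^{\theta/4}$. Moreover $\vartheta$ is
independent of $\lambda$, and $\E[1/V''(\vartheta_1)]<\infty$. Inserting
\eqref{eq:pointwise} and \eqref{eq:low} into \eqref{eq:grad}, we find
\[
\|\Gamma\1_{\cA_\alpha}\|_2\lesssim\ell^{-2}\big(\epsilon'+\epsilon\,nC_{n,\ell}\big)
+\sum_{j\ge0}r_j^{\theta/4}\log(1/r_j)+N^{2\alpha}r_{j_*}^{\theta/4}.
\]
The last term tends to zero by the choice of $\alpha$. We make the others as small
as we wish by choosing first $\ell$, then $\epsilon'$ (which fixes $n$), and then
$\epsilon$. By \eqref{eq:condvar}, this proves the proposition.
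\end{proof}

\subsection{Final comparison}

\begin{proof}[Proof of Theorem~\ref{thm:gmc}]
Since $\E\mu_N(f)=\int f$, the pairs $(\xi,\mu_N(f))\in\R^{\mathbb N}\times\R$ are
tight. Let $(\xi,M)$ be a limit in law along a subsequence, and write
$\xi_{\le n}=(\xi_1,\dots,\xi_n)$. For a bounded continuous $G\ge0$ on $\R^n$,
Proposition~\ref{prop:onepoint} and dominated convergence give
\[
\E[\mu_N(f)G(\xi^N)]=\int f(x)\,\E_{\Q_x}G(\xi^N)\,\d x\ \longrightarrow\
\int f(x)\,\E G(\xi_{\le n}+\gamma p(x))\,\d x=\E[\mu^{(n)}(f)G(\xi_{\le n})].
\]
By Fatou's lemma, $\E[M|\xi_{\le n}]\le\mu^{(n)}(f)$. Letting $n\to\infty$ gives
$\E[M|\xi]\le\mu_\gamma(f)$. If $\gamma\ge\sqrt{2\beta}$, then $M=0$ and we are done.

Let $\gamma<\sqrt{2\beta}$. By Proposition~\ref{prop:mass}, $\mu_N(f)$ is uniformly
integrable. So the inequalities above are equalities, and
$\E[M|\xi]=\mu_\gamma(f)$. Take $\epsilon_0>0$, and $n,\epsilon$ as in
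Proposition~\ref{prop:conc}. Let $k$ be the density of
$\epsilon(\vartheta_1,\dots,\vartheta_n)$, which is bounded, continuous and positive.
Then
\[
\E\Var(F_N\,|\,\tilde\xi^N)=\int_{\R^n}\Big(\E[F_N^2\,k(y-\xi^N)]
-\frac{\E[F_N\,k(y-\xi^N)]^2}{\E\,k(y-\xi^N)}\Big)\d y.
\]
The integrand is non-negative. As $F_N^2$ is uniformly integrable, it converges
pointwise to the same expression for $F_\infty=\log(1+M)$ and $\xi_{\le n}$. With
$\vartheta$ independent of $(\xi,M)$, Fatou's lemma gives
\[
\E\Var(F_\infty\,|\,\xi)=\E\Var(F_\infty\,|\,\xi,\vartheta)
\le\E\Var\big(F_\infty\,\big|\,(\xi_k+\epsilon\vartheta_k)_{k\le n}\big)\le\epsilon_0.
\]
Since $\epsilon_0$ is arbitrary, $M$ is a function of $\xi$. Hence
$M=\mu_\gamma(f)$.

We have shown that $(\xi,\mu_N(f))\to(\xi,\mu_\gamma(f))$ in law along the full
sequence. As $\mu^{(n)}(f)$ is a continuous function of $\xi$, it follows that
\[
\lim_N\E\big[1\wedge|\mu_N(f)-\mu^{(n)}(f)|\big]
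=\E\big[1\wedge|\mu_\gamma(f)-\mu^{(n)}(f)|\big].
\]
The right side tends to $0$ as $n\to\infty$. So $\mu_N(f)\to\mu_\gamma(f)$ in
probability, and in $L^1$ by uniform integrability.
\end{proof}

\appendix

\section{The inverse Joukowsky transform and Hermite polynomials}\label{app}

Write $\zeta=e^{-a-\i\theta}$ with $a>0$ and, by symmetry, $\theta\in[0,\pi]$. Then
\[
z=\cosh(a+\i\theta),\quad\sigma=\sinh(a+\i\theta),\quad
\eta=\sinh a\sin\theta,\quad\kappa=\cosh a-|\cos\theta|,\quad\Im\sigma=\eta\coth a.
\]
For $\phi\in[0,\pi]$ we have
$|z-\cos\phi|=|\zeta-e^{-\i\phi}||\zeta-e^{\i\phi}|/(2|\zeta|)$. The first factor is
at least $1-|\zeta|$. The second is at least
$\min|\zeta\pm1|\asymp|1-\zeta^2|$. Both bounds are attained up to constants at
$\phi=\theta$, which gives the estimate for $d$ in \eqref{eq:J2}. The other two
follow from $|z\pm1|=|1\pm\zeta|^2/(2|\zeta|)$ and
$\coth a\asymp(1-|\zeta|)^{-1}\asymp|\sigma|/d$.

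Replacing $\zeta$ by $\zeta_t=e^t\zeta$ with $t\le0$ increases $a$ and fixes $\theta$.
It therefore increases $\eta$ and $\kappa$, and preserves $\mathscr D$. Moreover
$|1-\zeta_t^2|\ge1-|\zeta_t|\ge1-e^t$, and
$|1-\zeta^2|\le|1-\zeta_t^2|+1-|\zeta_t|^2\le2|1-\zeta_t^2|$.

The next lemma is a form of the classical Plancherel--Rotach asymptotics. We
include a proof in order to have the error term that we need.

\begin{lemma}\label{lem:hermite}
Let $X_\pi$ be defined as $X$, with the zeros of $\pi_N$ in place of the
eigenvalues. Then $X_\pi(z)=-\frac12\log(1-\zeta^2)+O(1/\cN(z))$ on
$\C\setminus[-1,1]$.
\end{lemma}

\begin{proof}
Define $S,\Delta,Y,\Lambda$ from the zeros of $\pi_N$, which lie in $[-1,1]$. The
Hermite equation $\pi_N''-4Nz\pi_N'+4N^2\pi_N=0$ says that $Y=-S'$. By
\eqref{eq:YL}, $\Lambda\lesssim1/\eta$, and by \eqref{eq:stab},
$|\Delta|\lesssim d/\eta^2$. The Cauchy argument in the proof of
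Lemma~\ref{lem:out} improves this to $|\Delta|\lesssim1/d$, and so
$|\Delta'|\lesssim1/d^2$. Since $4N\sigma\Delta=Nm'+\Delta^2+\Delta'$,
\[
\frac{\d}{\d t}X_\pi(z_t)=-\sigma(z_t)\Delta(z_t)
=\frac{\zeta_t^2}{1-\zeta_t^2}+O\Big(\frac1{Nd(z_t)^2}\Big).
\]
Integrate over $t\le0$ and use \eqref{eq:drift}, which holds for every
$z\notin[-1,1]$.
\end{proof}

\begin{thebibliography}{CMNN26}\small
\bibitem[AHMP24]{AHMP24} J. Angst, R. Herry, D. Malicet, G. Poly. Sharp total variation rates of convergence for fluctuations of linear statistics of $\beta$-ensembles. arXiv:2403.17211.
\bibitem[Ber17]{Ber17} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem[BEY14]{BEY14} P. Bourgade, L. Erd\H{o}s, H.-T. Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332 (2014).
\bibitem[BF22]{BF22} P. Bourgade, H. Falconet. Liouville quantum gravity from random matrix dynamics. Preprint, 2022.
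\bibitem[BL76]{BL76} H. J. Brascamp, E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).
\bibitem[BL00]{BL00} S. G. Bobkov, M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem[BLZ23]{BLZ23} P. Bourgade, P. Lopatto, O. Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. arXiv:2312.13335.
\bibitem[BMP22]{BMP22} P. Bourgade, K. Mody, M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390 (2022); arXiv:2103.06841.
\bibitem[Bou22]{Bou22} P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem[BWW18]{BWW18} N. Berestycki, C. Webb, M. D. Wong. Random Hermitian matrices and Gaussian multiplicative chaos. \emph{Probab. Theory Related Fields} 172 (2018).
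\bibitem[CFLW21]{CFLW21} T. Claeys, B. Fahs, G. Lambert, C. Webb. How much can the eigenvalues of a random Hermitian matrix fluctuate? \emph{Duke Math. J.} 170 (2021).
\bibitem[CL97]{CL97} E. C\'epa, D. L\'epingle. Diffusing particles with electrostatic repulsion. \emph{Probab. Theory Related Fields} 107 (1997).
\bibitem[CMNN26]{CMNN26} R. Chhaibi, P.-L. M\'eliot, J. Najnudel, A. Nikeghbali. Fisher--Hartwig asymptotics and critical moments for the circular beta ensemble. arXiv:2611.02205.
\bibitem[CN26]{CN26} R. Chhaibi, J. Najnudel. On the circle, Gaussian multiplicative chaos and Beta ensembles match exactly. \emph{J. Eur. Math. Soc.} 28 (2026).
\bibitem[Eld13]{Eld13} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[EMZ20]{EMZ20} R. Eldan, D. Mikulincer, A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48 (2020).
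\bibitem[HL19]{HL19} J. Huang, B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} 175 (2019).
\bibitem[Joh98]{Joh98} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91 (1998).
\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem[Kiv20]{Kiv20} P. Kivimae. Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles. arXiv:2012.09969.
\bibitem[LLW19]{LLW19} G. Lambert, M. Ledoux, C. Webb. Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47 (2019).
\bibitem[LN24]{LN24} G. Lambert, J. Najnudel. Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E. Preprint, 2024.
\bibitem[LP20]{LP20} G. Lambert, E. Paquette. Strong approximation of Gaussian $\beta$-ensemble characteristic polynomials: the edge regime and the stochastic Airy function. arXiv:2009.05003.
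\bibitem[LP23]{LP23} G. Lambert, E. Paquette. Strong approximation of Gaussian $\beta$ ensemble characteristic polynomials: the hyperbolic regime. \emph{Ann. Appl. Probab.} 33 (2023); arXiv:2001.09042.
\bibitem[LP25]{LP25} G. Lambert, E. Paquette. Bulk asymptotics of the Gaussian $\beta$-ensemble characteristic polynomial. arXiv:2508.01458.
\bibitem[Sha16]{Sha16} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270 (2016).
\end{thebibliography}

\end{document}
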